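\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\O{{\mathcal O}}
\def\o{{\mathfrak o}}
\def\p{{\mathfrak p}}
\def\P{{\mathfrak P}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\Gal{{\rm Gal}}
\def\tr{{\rm tr}}

\begin{document}
\title{Commutators in $\SL_3$ over rings of $S$-integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every element of $\SL_3(\Z[1/N])$, $N>1$, is a commutator. The same holds over every principal ring of $S$-integers other than $\Z$ and the rings of integers of totally imaginary fields.
\end{abstract}

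\section{Introduction}
Ore conjectured that every element of a non-abelian finite simple group is a commutator $[A,B]=ABA^{-1}B^{-1}$. This is now a theorem \cite{LOST}, and the case of $\SL_n$ over a field goes back to Thompson \cite{Th}. Shalev \cite{Sh} asked what happens over rings, in particular for $\SL_n(\Z)$ with $n\ge3$. Avni, Gelander, Kassabov and Shalev \cite{AGKS} obtained positive results over local rings with large residue field.

For $S$-arithmetic groups the question is Diophantine. Bounded generation shows that a bounded number of commutators suffices, and the problem of making this number small is discussed in \cite{DV,HSVZ,AM}. Ghosh, Meiri and Sarnak \cite{GMS} studied single commutators in $\SL_2$. They showed that for primes $\ell\equiv\pm1 \pmod 5$ the group $\SL_2(\Z[1/\ell])$ has non-commutators that are commutators in every finite quotient. We know of no ring of $S$-integers over which $\SL_3$ had been shown to consist of commutators.

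Let $k$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\O$ the ring of $S$-integers. Call $\O$ {\it admissible} if $|S|\ge2$ and $S$ contains a real or a finite place. This excludes only $\Z$ and the full rings of integers of totally imaginary fields. Call a $3\times3$ matrix over a field {\it regular} if its minimal polynomial has degree three. Our results, all unconditional, are the following.
\begin{enumerate}
\item If $\O$ is admissible and principal, for example $\Z[1/N]$ with $N>1$ or $\Z[\sqrt2]$, then every element of $\SL_3(\O)$ is a commutator (Theorem \ref{T:main}).
\item For admissible $\O$ of any class number, every regular element of $\SL_3(\O)$ is a commutator (Theorem \ref{T:main}).
\item For admissible $\O$ and all $n\ge3$, every element of $\SL_n(\O)$ is a product of four unitriangular matrices, and four is optimal (Theorem \ref{T:four}). This length was studied in \cite{DV,VSS}. It was known to be at most five for $\Z[1/p]$ \cite{Vs} and at most nine in general \cite{MRS}.
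\item Statement (1) fails for some totally imaginary rings of integers with infinitely many units (Proposition \ref{P:counter}).
\end{enumerate}
We do not settle Shalev's question over $\Z$ itself, where there are too few units for our method. Nor do we treat commutators for $n>3$, or non-regular elements when $\O$ is not principal.

The proof reduces the equation $[A,B]=C$ to a pair of divisibilities
$$x\mid f(y),\qquad y\mid g(x),$$
where $f=(T-1)g$ is the characteristic polynomial of $B$, and $x$ and $y$ are required to be norms up to fixed constants. Pairs of this shape were studied by Mordell \cite{Mo}, Schinzel \cite{Sch}, and Koll\'ar and Li \cite{KL}. We solve ours by taking $x$ and $y$ to be essentially high powers of primes, modulo which a fixed unit generates a subgroup of bounded index. Prime powers are used in this way in \cite{Vs,MRS}. The remaining finite index is removed by making the two primes primitive roots of each other, up to a fixed power. For this we use the sieve, as in the work on Artin's conjecture \cite{GM,HB}.

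Section \ref{sec:div} solves the divisibilities. Section \ref{sec:par} parametrizes solutions of the commutator equation, and Section \ref{sec:loc} constructs local solutions. Section \ref{sec:main} proves the main theorem. Section \ref{sec:four} treats unitriangular factorizations, and Section \ref{sec:ex} contains the counterexamples.

\section{A pair of divisibilities}\label{sec:div}
Let $\O$ be admissible, and fix a non-complex place $w_0\in S$. Let $E/k$ be an extension of degree one or two in which $w_0$ splits completely. Write $N=N_{E/k}$ and $E_w=E\otimes k_w$. For a set $\Sigma$ of places of $k$, ``outside $\Sigma$'' means at all places that do not lie over $\Sigma$.

\begin{prop}\label{P:div}
Let $\Sigma\supset S$ be finite, and let $c,c'\in k^*$ and $\lambda\in E^*$ be units outside $\Sigma$. Let $(\alpha_w,\beta_w)\in k_w^*\times E_w^*$ be given for $w\in\Sigma\setminus S$. Then there is a pair $(\alpha,\beta)\in k^*\times E^*$, arbitrarily close to the given pairs and integral outside $\Sigma$, such that outside $\Sigma$
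\begin{equation}\label{E:div}
\alpha\mid c'N(\beta)-1,\qquad \beta\mid c\alpha-\lambda .
\end{equation}
\end{prop}

We use {\it Dirichlet's theorem} in the following form, which is a consequence of class field theory and Chebotarev's theorem. Suppose that a coset of an open subgroup of $F_w^*$ is given at each place $w$ over $\Sigma$ of a number field $F\supset k$. Then for infinitely many primes $\P$ of degree one, some element of $F^*$ lies in these cosets and has divisor $\P$ outside $\Sigma$.

\subsection{Preparation}
For a number field $F$ let $m_F$ be the number of roots of unity in $F$, and put $m=m_k$. Add to $\Sigma$ the places dividing $m_E$ and those ramified in $E$, with $(\alpha_w,\beta_w)=(1,1)$. This is harmless, since \eqref{E:div} holds at any place where $\alpha$ and $\beta$ are units.

Using Hilbert symbols of order $m$, put
$$J_w=(c\alpha_w,\,c'N(\beta_w))_w\prod_{w'\mid w}(\lambda,\beta_w)_{w'}^{-1},$$
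where $w'$ runs over places of $E$. For $w\in S$ the pair $(\alpha_w,\beta_w)$ is at our disposal. Since $w_0$ splits, we can make $c'N(\beta_{w_0})$ a uniformizer, or a negative number if $w_0$ is real. Then $J_{w_0}$ takes every value in $\mu_m$ as $\alpha_{w_0}$ varies. So we may assume that
\begin{equation}\label{E:J}
\prod_{w\in\Sigma}J_w=1 .
\end{equation}

For each place $w$ of $k$ or $E$ over $\Sigma$, choose an open subgroup $K_w$ of the local multiplicative group, consisting of $m_E$-th powers. At archimedean places take the identity component. At finite places take a group of principal units, so small that the cosets of $\alpha_w$ and $\beta_w$ lie in the required neighbourhoods. Each $J_w$ is constant on these cosets.

By Dirichlet's theorem, choose $\alpha_0\in k^*$ in the cosets $\alpha_wK_w$, with divisor a single prime $\p_0$ outside $\Sigma$. Add $\p_0$ to $\Sigma$, with $\alpha_{\p_0}=\alpha_0$ and with $\beta_{\p_0}$ a unit such that $c'N(\beta_{\p_0})=1$. Choose groups $K_w$ over $\p_0$ as before. Then $J_{\p_0}=1$, and \eqref{E:div} holds at $\p_0$ throughout the new cosets. From now on $\Sigma$ is fixed, and $\alpha_0$ is a unit outside $\Sigma$.

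For $F=k$ or $E$, let $H_F$ be the class field of $F$ defined by the $K_w$ over $\Sigma$ and the full unit groups elsewhere. Let $L_0$ be a finite Galois extension of $\Q$ containing $H_k$, $H_E$ and an $m_E$-th root of $\lambda$. Let $q$ be a multiple of $m_E$, of the conductor of $L_0\cap\Q^{\rm ab}$, and of every prime that lies below $\Sigma$, ramifies in $L_0$, or is at most $m_E+1$. Put $L=L_0(\mu_q)$. Then $L$ is unramified outside $q$, and $L\cap\Q^{\rm ab}=\Q(\mu_q)$.

\subsection{Choosing primes}
Let $F=k$ or $E$, and let $\O_F$ be its full ring of integers. Fix the following:
\begin{itemize}
\item a squarefree integer $D$ prime to $q$, and an $m_F$-th power $\rho\in(\O_F/D)^*$;
\item an element $a\in F^*$ that is a unit outside $\Sigma$ and $D$, and has valuation one at some place $w_1\mid D$;
\item an element $b$, equal to $1$ if $F=k$, and to $1$ or $\lambda^{-1}$ if $F=E$.
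\end{itemize}
Call a rational prime $p$ {\it suitable} for $(F,a,b,\rho)$ if it splits completely in $L$, satisfies $p\equiv1+q\pmod{q^2}$, and is the norm of some $\pi\in\O_F$ such that
$$\pi\in K_w\text{ for all $w$ over }\Sigma,\qquad \pi\equiv\rho\pmod D,\qquad ab\text{ is a $q$-th power modulo }\pi .$$
For such a prime, $(p-1)/q$ is prime to $q$.

\begin{lemma}\label{L:primes}
There are infinitely many suitable primes. Suppose moreover that $N_{F/\Q}(\rho)\not\equiv1$ modulo every prime factor of $D$. Then for some $\delta>0$ and all large $X$, there are $\gg X/\log^2X$ suitable primes $p\in(X/2,X]$ such that $(p-1)/q$ has no prime factor below $X^\delta$.
\end{lemma}

\begin{proof}
Let $R$ be the class field of $F$ obtained by adding the modulus $D$ to the definition of $H_F$. Put $L_1=R\,L(\mu_{q^2})$. Since $L(\mu_{q^2})$ is unramified at $D$, its intersection with $R$ is $H_F$. So some $\sigma\in\Gal(L_1/L)$ acts on $R$ as the Artin symbol of $\rho^{-1}$, and on $\mu_{q^2}$ by the exponent $1+q$. Below a degree one prime of $L$ with Frobenius $\sigma$, we find $p$ and $\pi$ with all the required properties except possibly the one on $ab$.

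The field $L_2=L((ab)^{1/q})$ is cyclic of degree $q$ over $L$, so $L_1\cap L_2=L((ab)^{1/j})$ for some $j\mid q$. We claim that $j\mid m_F$. Some element $\iota$ of an inertia group over $w_1$ in $\Gal(\bar F/F)$ multiplies $a^{1/j}$ by a primitive $j$-th root of unity $\zeta$. For $\gamma\in\Gal(\bar F/F)$, the conjugate $\gamma\iota\gamma^{-1}$ multiplies $a^{1/j}$ by $\gamma(\zeta)$. Both elements fix $L(\mu_{q^2})$ and $b^{1/j}$, which are unramified over $w_1$. They agree on the abelian extension $R$ of $F$, hence on $L_1$, hence on $(ab)^{1/j}$. Thus $\gamma(\zeta)=\zeta$ for all $\gamma$, which proves the claim.

Take a prime of $L$ with Frobenius $\sigma$, and $\pi$ as above. Then $\pi$ is a local $m_F$-th power over $\Sigma$ and $D$. By Hilbert reciprocity for $(a,\pi)$, the element $a$ is an $m_F$-th power modulo $\pi$. Also $b$ is an $m_F$-th power in $L$. So our prime splits in $L((ab)^{1/m_F})$, and $\sigma$ is trivial on $L_1\cap L_2$. Extend $\sigma$ to $L_1L_2$ trivially on $L_2$, and then to the Galois closure $\tilde L$ of $L_1L_2$ over $\Q$. Let $\mathcal C$ be its conjugacy class in $\Gal(\tilde L/\Q)$. Every large prime with Frobenius class $\mathcal C$ is suitable.

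Under the additional hypothesis, $(p-1)/q$ is prime to $qD$ for all these primes, because $p\equiv N_{F/\Q}(\rho)\pmod D$. The field $\tilde L$ is unramified outside $qD$, so $\tilde L\cap\Q(\mu_d)=\Q$ when $d$ is prime to $qD$. Let $\pi_{\mathcal C}(X;d)$ count the primes $p\le X$ of class $\mathcal C$ with $p\equiv1\pmod d$. The theorem of Murty and Murty \cite{MM} gives $\theta>0$ such that
$$\sum_{d\le X^\theta,\ (d,qD)=1}\Big|\pi_{\mathcal C}(X;d)-\frac{|\mathcal C|}{[\tilde L:\Q]}\,\frac{{\rm li}(X)}{\varphi(d)}\Big|\ll\frac X{\log^3X}.$$
Now sift the numbers $p-1$, for $p\in(X/2,X]$ of class $\mathcal C$, by the primes $\ell<X^\delta$ not dividing $qD$. These $\ell$ are odd and have local density $1/(\ell-1)$. For small $\delta$, the fundamental lemma of the sieve \cite[Chapter 6]{FI} leaves $\gg X/\log^2X$ primes.
\end{proof}

Put $d=[k:\Q]$. The {\it size} of an algebraic number is the largest absolute value of its conjugates.

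\begin{lemma}\label{L:count}
Let $0<\delta\le1/2$. Let $\mathcal P\subset\O_k$ consist of elements of size $O(X^{1/d})$ whose norms are distinct primes. Let $\p$ be an unramified prime of $k$ of prime norm $p\in(X/2,X]$, where $p\equiv 1\pmod q$ and $(p-1)/q$ has no prime factor below $X^\delta$. Then all but $O(X^{1-\delta})$ elements of $\mathcal P$ have norm different from $p$ and are not $\ell$-th powers in $k_\p$ for any prime $\ell$ dividing $p(p-1)/q$.
\end{lemma}

\begin{proof}
A nonzero element of $\p^i$ has size at least $p^{i/d}$. So for $i=1,2$, a residue class modulo $\p^i$ contains $O(1)$ elements of size $O(X^{i/d})$. At most $1/\delta$ primes $\ell$ divide $(p-1)/q$. For each of them, the $\ell$-th powers of units fill at most $X^{1-\delta}$ classes modulo $\p$.

For $\ell=p$, the $p$-th powers of units fill $p-1$ classes modulo $\p^2$. If $M$ elements of $\mathcal P$ are such powers, then so are their $\binom M2$ pairwise products. These are distinct and have size $O(X^{2/d})$. Thus $M=O(X^{1/2})$.
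\end{proof}

\subsection{Proof of Proposition \ref{P:div}}
{\it Step 1.} Choose $\beta_0\in E^*$ in the prescribed cosets, with divisor outside $\Sigma$ a prime $\P_1$ of degree one over a rational prime $p_1\nmid q$. Let $\p_1$ be the prime of $k$ below $\P_1$. Put $x_0=c\alpha_0$ and $y_0=c'N(\beta_0)$. Outside $\Sigma$, the element $x_0$ is a unit and $y_0$ has divisor $\p_1$. Hilbert reciprocity in $k$ and in $E$, together with \eqref{E:J}, gives
$$(x_0,y_0)_{\p_1}=(\lambda,\beta_0)_{\P_1}.$$
So $\lambda/x_0$ is an $m$-th power in the common residue field of $\p_1$ and $\P_1$.

{\it Step 2.} Apply Lemma \ref{L:primes} to $(k,y_0,1,\rho)$ with $D=p_1$. Here $\rho$ is $\lambda/x_0$ modulo $\p_1$, and $1$ modulo the other primes over $p_1$. We obtain $\alpha_1$, generating a prime $\p_2$ of norm $p_2$. With $x_1=x_0\alpha_1$ we have
$$x_1\equiv\lambda\pmod{\P_1},\qquad y_0\text{ is a $q$-th power modulo }\p_2 .$$

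{\it Step 3.} Let $D=p_1p_2$. Choose a prime $\P_2$ of $E$ over $\p_2$, and primitive roots $z_i$ modulo $p_i$. Let $\rho'\in(\O_E/D)^*$ be $z_i^{m_E}$ modulo $\P_i$ for $i=1,2$, and $1$ modulo the other primes over $D$. Since $p_i>m_E+1$, the second part of Lemma \ref{L:primes} applies both to $(k,y_0,1,N(\rho'))$ and to $(E,x_1,\lambda^{-1},\rho')$.

For each prime obtained, fix one element $\pi\in\O_F$. The units of $\O_F$ that lie in all the $K_w$ and are $1$ modulo $D$ have finite index. So by the unit theorem we may assume that $\pi$ has size $O(X^{1/[F:\Q]})$. In the second family, $N(\pi)$ then has size $O(X^{1/d})$.

Both families have $\gg X/\log^2X$ members. By Lemma \ref{L:count}, for large $X$ we can choose $\alpha_2$ in the first family and $\beta_1$ in the second so that each of $\alpha_2$ and $N(\beta_1)$ satisfies the conclusion of that lemma at the prime generated by the other. We also require $X^\delta>p_1p_2$. Write $\p_3=(\alpha_2)$ and $\P_4=(\beta_1)$, with norms $p_3\ne p_4$. For every $j\ge1$:
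\begin{itemize}
\item modulo $\P_4^j$, the $q$-th powers of units form a cyclic group of order $p_4^{j-1}(p_4-1)/q$, which is generated by $\alpha_2^q$ and contains $\lambda/x_1$;
\item modulo $\p_3^j$, they form a cyclic group of order $p_3^{j-1}(p_3-1)/q$, which is generated by $N(\beta_1)^q$ and contains $y_0$.
\end{itemize}
Modulo $\p_2$, the $q$-th powers contain $y_0$ and are generated by $N(\beta_1)^q\equiv z_2^{qm_E}$, because $(p_2-1)/q$ is prime to $m_E$.

{\it Step 4.} Since $|S|\ge2$, there is $\varepsilon\in\O^*$ of infinite order. Replacing it by a power, assume that it lies in every $K_w$ over $\Sigma\setminus S$ and is $1$ modulo $p_1p_2p_3p_4$. Choose $j$ so that, in both $k_{\p_3}=\Q_{p_3}$ and $E_{\P_4}=\Q_{p_4}$, the closure of $\varepsilon^{2\Z}$ contains all units that are $1$ modulo the $j$-th power of the prime.

The two orders displayed in Step 3 have no prime factor below $p_1p_2$. By the Chinese remainder theorem there are integers $h,h'\ge1$ with
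$$p_1-1\mid h,\qquad x_1\alpha_2^{qh}\equiv\lambda\pmod{\P_4^j},\qquad y_0N(\beta_1)^{qh'}\equiv1\pmod{\p_2\p_3^j}.$$
By the choice of $j$, there are then integers $i,i'$ such that
$$\alpha=\alpha_0\alpha_1\alpha_2^{qh}\varepsilon^i,\qquad\beta=\beta_0\beta_1^{qh'}\varepsilon^{i'}$$
satisfy $c\alpha\equiv\lambda\pmod{\P_4^{qh'}}$ and $c'N(\beta)\equiv1\pmod{\p_3^{qh}}$. The congruences modulo $\P_1$ and $\p_2$ still hold. Outside $\Sigma$, the divisors of $\alpha$ and $\beta$ are $\p_2\p_3^{qh}$ and $\P_1\P_4^{qh'}$. This gives \eqref{E:div}. Over $\Sigma\setminus S$, both elements lie in the prescribed cosets. \qed

\section{Parametrizing commutators}\label{sec:par}
\subsection{Data}
Let $K$ be a field of characteristic zero. Let $C\in\SL_3(K)$ have characteristic polynomial $T^3-\sigma T^2+\sigma'T-1$. For $s\in K\setminus\{2\}$ and $v\in K^3$ put
$$g=T^2-sT+1,\qquad f=(T-1)g,\qquad r=\det(v,Cv,C^{-1}v).$$
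We always write $B'=CB$. Thus $C=[A,B]$ means that $ABA^{-1}=B'$.

\begin{lemma}\label{L:B}
Suppose $r\ne0$, and let $x,y\in K^*$. There is a unique $B$ such that $Bv=v$, both $B$ and $B'$ have characteristic polynomial $f$, and
\begin{equation}\label{E:xy}
\det(v,B'v,B'^2v)=rx,\qquad\det(v,C^{-1}v,BC^{-1}v)=-ry .
\end{equation}
In the basis $(e_1,e_2,e_3)=(v,Cv,C^{-1}v)$ it is
\begin{equation}\label{E:B}
B=\begin{pmatrix}1&s+1-y-\sigma x&u+\sigma'-\sigma y\\0&x&y\\0&-g(x)/y&s-x\end{pmatrix},\qquad u=\frac{g(x)-f(y)-1}{xy}.
\end{equation}
\end{lemma}

\begin{proof}
We have $Ce_1=e_2$, $Ce_2=-\sigma'e_1+\sigma e_2+e_3$ and $Ce_3=e_1$. The first column of $B$ is $e_1$, and \eqref{E:xy} says that its second row is $(0,x,y)$. The lower block has characteristic polynomial $g$, which determines the third row. Then
$$B'=\begin{pmatrix}0&-g(x)/y-\sigma'x&*\\1&h&h'\\0&x&y\end{pmatrix},\qquad h=B_{12}+\sigma x,\quad h'=B_{13}+\sigma y .$$
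Its determinant is $1$. Its trace and the sum of its principal $2\times2$ minors both equal $s+1$ exactly when $h=s+1-y$ and $h'=u+\sigma'$.
\end{proof}

A {\it datum} is a tuple $(s,v,\eta,\xi)$ with $s\ne2$, $r\ne0$, $\eta\in(K[T]/f)^*$ and $\xi\in(K[T]/g)^*$. We represent $\eta$ and $\xi$ by polynomials of degree at most two and one, so that the data form a Zariski open subset of $K^9$.

Given a datum, put
$$x=N(\eta)/r,\qquad y=-N(\xi)/r,$$
where $N$ is the norm to $K$. Let $B$ be as in Lemma \ref{L:B}. Since $g(1)\ne0$, we have $K^3=Kv\oplus\ker g(B)$. So there are unique vectors $b,b'$ with
\begin{equation}\label{E:bb}
g(B)b=v,\qquad\xi(B)b\equiv C^{-1}v\pmod{Kv},\qquad\eta(B')b'=v .
\end{equation}
By \eqref{E:xy},
$$\det(b,Bb,B^2b)=\det(v,b,Bb)=\frac{-ry}{N(\xi)}=1,\qquad\det(b',B'b',B'^2b')=\frac{rx}{N(\eta)}=1 .$$
Define $A$ by $AB^ib=B'^ib'$ for $i=0,1,2$. Then $A,B\in\SL_3(K)$ and $[A,B]=C$. The entries of $A$ and $B$ are regular functions of the datum.

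\begin{lemma}\label{L:converse}
Let $C=[A,B]$ with $A,B\in\SL_3(K)$. Suppose that $B$ has characteristic polynomial $f$ and fixes $v$, that $r$ and the two determinants in \eqref{E:xy} are nonzero, and that $\det(v,b,Bb)=1$ for some $b$. Then $(A,B)$ comes from a datum $(s,v,\eta,\xi)$.
\end{lemma}

\begin{proof}
Adding a multiple of $v$ to $b$, assume that $g(B)b=v$. Then $\det(b,Bb,B^2b)=1$, and $b'=Ab$ has the same property for $B'$. Define $\xi$ and $\eta$ by \eqref{E:bb}. The determinants in \eqref{E:xy} are then $N(\eta)$ and $N(\xi)$, and the uniqueness in Lemma \ref{L:B} finishes the proof.
\end{proof}

\subsection{Integrality}
\begin{lemma}\label{L:int}
Let $\o$ be a discrete valuation ring with fraction field $K$, and let $C\in\SL_3(\o)$. Take a datum with coordinates in $\o$, for which $r$ and $g(1)$ are units. Suppose that $\eta$ divides $T-y$ in $\o[T]/f$, and that $\xi$ divides $T-x$ in $\o[T]/g$. Then $A,B\in\SL_3(\o)$.
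\end{lemma}

\begin{proof}
Taking norms gives $x\mid f(y)$ and $y\mid g(x)$. Since $f(0)=-1$, one of $x,y$ is a unit. The numerator of $u$ is $-f(y)$ modulo $x$ and $g(x)$ modulo $y$. So $u\in\o$. As $e_1,e_2,e_3$ is a basis of $V=\o^3$, the matrix $B$ is integral.

Let $R=\o[T]/f$ act on $V$ through $B'$. The ring $R/\eta$ is a quotient of $R/(T-y)=\o/f(y)$, and has the same length as $\o/x$. So $\eta$ generates the ideal $(x,T-y)$. The submodule $Rv$ is spanned by $e_1,e_2,xe_3$, and $V/Rv$ is killed by $x$ and $T-y$. Thus $\eta V\subset Rv$, that is, $V\subset Rb'$. Since $\det(b',B'b',B'^2b')=1$, the vectors $B'^ib'$ form a basis of $V$.

Next let $\o[T]/g$ act on $V/\o v$ through $B$. The quotient by the submodule generated by $e_3$ is $\o/y$, with $T$ acting as $x$. The same argument shows that the image of $b$ generates $V/\o v$. Since $g(1)$ is a unit, $V=\o v\oplus\ker(g(B)|_V)$, and the first component of $b$ is $v/g(1)$. So $b\in V$, and the vectors $B^ib$ form a basis of $V$. Hence $A$ is integral.
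\end{proof}

\begin{example}
Suppose that $C\in\SL_3(\Z)$ and that $r=\pm1$ for some $v\in\Z^3$. Then the datum $(1,v,1,1)$ satisfies Lemma \ref{L:int} at every prime, so $C$ is a commutator. In general no such $v$ exists, since $\Z^3$ need not be a cyclic $\Z[C]$-module. The divisibilities are needed to compensate for the primes dividing $r$.
\end{example}

\section{Local solutions}\label{sec:loc}
Let $\o$ be the ring of integers of $k_\p$, and let $C\in\SL_3(\o)$ be regular over $k_\p$. Let $\Omega_\p$ be the set of data over $k_\p$ for which $A,B\in\SL_3(\o)$. It is open in $k_\p^9$.

Write $C=\gamma+aX$, where $\gamma\in\o^*$, $a\in\o$, and $X$ is an integral matrix that is not scalar modulo $\p$. If $C$ is not scalar modulo $\p$, we take $\gamma=a=1$. In all cases $\gamma^3\equiv1\pmod a$.

\begin{lemma}\label{L:localB}
Let $v\in\o^3$ be such that $v$ and $Xv$ are independent modulo $\p$. Let $s\in\o$ satisfy $(\gamma-1)(s+1)\in a\o$. Then there is $B\in\SL_3(\o)$ fixing $v$ such that $B$ and $B'$ have characteristic polynomial $f$, the two determinants in \eqref{E:xy} are nonzero, and $\det(v,b,Bb)=1$ for some $b$.
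\end{lemma}

\begin{proof}
Put $c=Xv$ and $c'=-\gamma^{-1}C^{-1}Xv$, so that $Cv=\gamma v+ac$ and $C^{-1}v=\gamma^{-1}v+ac'$. The vectors $Cv$ and $Xv$ are independent modulo $\p$, hence so are $v$ and $c'$.

Choose $e\in\o^3$ with $\det(v,c,e)=1$. We may replace $e$ by $e+\mu c$ for $\mu\in\o$. Avoiding at most one residue class of $\mu$, we arrange that $v,c',e$ is also a basis. Define $B_0$ by
$$B_0v=v,\qquad B_0c=e,\qquad B_0e=se-c .$$
If $c'\equiv c_1c+c_2e\pmod{\o v}$, then $\det(v,c',B_0c')=c_1^2+sc_1c_2+c_2^2$. Changing $\mu$ shifts $c_1$ by multiples of $c_2$. So, avoiding at most two more values of $\mu$, we make this determinant nonzero.

Put $B=B_0+v\otimes\tau$, where $\tau$ is an integral linear form with $\tau(v)=0$. Then $B$ has characteristic polynomial $f$, and
$$\tr B'=\tr(CB_0)+a\tau(c),\qquad\tr B'^{-1}=\tr(B_0^{-1}C^{-1})-a\tau(B_0^{-1}c').$$
The two traces on the right are congruent to $\gamma^{\pm1}(s+1)\equiv s+1$ modulo $a$. Since $v,c,B_0^{-1}c'$ is a basis, we can choose $\tau$ to make $\tr B'=\tr B'^{-1}=s+1$.

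The determinants in \eqref{E:xy} are $a^2\det(B_0^{-1}c',v,c)$ and $a^2\det(v,c',B_0c')$, which are nonzero. Finally, take $b=c$.
\end{proof}

\begin{lemma}\label{L:local}
\leavevmode
\begin{enumerate}
\item Let $s$ and $v$ be as in Lemma \ref{L:localB}. If $r\ne0$ and $f$ is separable modulo $\p$, then $\Omega_\p$ contains a datum with this $s$ and this $v$.
\item The set $\Omega_\p$ is always nonempty.
\item If $\p\nmid6$ and $C$ is regular modulo $\p$, then $\Omega_\p$ contains a datum with any given $s\in\o\setminus\{2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $B$ from Lemma \ref{L:localB}. The ring $\o[T]/f=\o\times\o[T]/g$ is a product of discrete valuation rings. So $\o^3$ is free of rank one over it, whether $T$ acts by $B$ or by $B'$. Hence $B$ and $B'$ are conjugate in $\GL_3(\o)$. Using units of the factor $\o$, we make the conjugating matrix have determinant one. Now apply Lemma \ref{L:converse}.

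(2) Choose $v$ as in Lemma \ref{L:localB} with $r\ne0$. This is possible because $C$ is regular. If $\p\nmid3$, apply (1) with $s=-1$. If $\p\mid3$ and $\gamma\equiv1\pmod a$, apply (1) with $s=0$.

In the remaining case, $\p\mid3$ and $\delta=\gamma-1\notin a\o$. Then $a$, $\delta$ and $a/\delta$ all lie in $\p$. Put
$$s=\gamma+\gamma^{-1}\pm a/\delta .$$
The two values differ by $2a/\delta$, so we can choose the sign so that $g(1)=2-s$ divides $a$. We have
$$\delta(s+1)=\gamma^{-1}(\gamma^3-1)\pm a\in a\o,\qquad f(\gamma)=\mp\gamma a,\qquad f\equiv(T-1)^3\pmod\p .$$
Take $B$ from Lemma \ref{L:localB}. In the basis $v,c,e$ of its proof, the first column of $B'-\gamma$ is $(0,a,0)$, while the determinant of $B'-\gamma$ is $a$ times a unit. So $B'-\gamma$ has a unit $2\times2$ minor, and $B'$ is a single Jordan block modulo $\p$.

Since $B\equiv B'\pmod\p$, the two matrices have a common cyclic vector $b$ over $\o$. The matrix $A_0\colon B^ib\mapsto B'^ib$ conjugates $B$ to $B'$. As $B'\equiv\gamma B\pmod a$, we have $\det A_0\equiv\gamma^3\equiv1\pmod a$. The matrix $1+\mu g(B)$ commutes with $B$ and has determinant $1+\mu g(1)$. So $A=A_0(1+\mu g(B))$ lies in $\SL_3(\o)$ for a suitable $\mu\in\o$. Apply Lemma \ref{L:converse}.

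(3) Choose $v\in\o^3$ with $r$ a unit. If $s\not\equiv2\pmod\p$, take $\eta=\xi=1$ and use Lemma \ref{L:int}. Otherwise let $B$ be given by \eqref{E:B} with $x=1$ and $y$ a unit. It is integral, and
$$\det(v,B'v,B'^2v)=r,\qquad\det(e_3,Be_3,B^2e_3)\equiv ry^2(y+\sigma-3)\pmod\p .$$
Take $y=1$ if $\sigma\equiv3\pmod\p$, and $y=(3-\sigma)/2$ if not. Then $y^2(y+\sigma-3)$ is a nonzero cube modulo $\p$. By Hensel's lemma, the determinant of the matrix $B^ie_3\mapsto B'^iv$ is the cube of a unit. So a scalar multiple $A$ of this matrix lies in $\SL_3(\o)$. Rescale $v$ so that $\det(v,e_3,Be_3)=1$, and apply Lemma \ref{L:converse}.
\end{proof}

\section{Commutators}\label{sec:main}
\begin{theorem}\label{T:main}
Let $\O$ be an admissible ring of $S$-integers. Every regular element of $\SL_3(\O)$ is a commutator in $\SL_3(\O)$. If $\O$ is principal, then every element of $\SL_3(\O)$ is a commutator.
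\end{theorem}

We need one more standard fact: the complement of a closed subset of codimension at least two in an affine space satisfies strong approximation off any place \cite[Lemma 1.1]{We}. We first dispose of the non-regular elements.

\begin{lemma}\label{L:nonreg}
If $\O$ is principal, then every non-regular $C\in\SL_3(\O)$ is a commutator.
\end{lemma}

\begin{proof}
There is $\gamma\in\O^*$ such that $C-\gamma$ has rank at most one. Let $a$ generate the ideal of its entries. Its trace is $\gamma^{-2}-\gamma$, so $a\mid\gamma^3-1$.

We claim that $\gamma$ and $a\O$ determine $C$ up to conjugacy in $\GL_3(\O)$. This is clear if $a=0$. Otherwise, in a suitable basis, the only nonzero row of $C-\gamma$ is the first. It equals $a(w_1,w_2,w_3)$ for a unimodular row $w$ with $aw_1=\gamma^{-2}-\gamma$. By conjugation we can act on $(w_2,w_3)$ by $\GL_2(\O)$, and add multiples of $w_1$ to its entries. This takes it successively to some $(w',0)$, to the unimodular pair $(w',w_1)$, and to $(1,0)$. The claim follows.

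Put $\delta=\gamma-1$ and $t=(\gamma^2+\gamma+1-a)/\gamma$, and let
$$A=\begin{pmatrix}\gamma^{-1}&-\delta\gamma^{-1}&-\gamma^{-1}\\0&1&-1\\0&0&\gamma\end{pmatrix},\qquad B=\begin{pmatrix}t-1&-1&0\\1&0&0\\0&\delta&1\end{pmatrix}.$$
Both lie in $\SL_3(\O)$. Multiplying out shows that $ABA^{-1}-\gamma B$ has first row
$$(-\delta t,\ \delta t\gamma^{-1},\ -a\gamma^{-2})$$
and that its other rows vanish. So $[A,B]-\gamma$ has rank at most one, and its entries generate $(\delta t,a)=(\gamma^3-1,a)=(a)$. By the claim, $C$ is conjugate to $[A,B]$ in $\GL_3(\O)$, and hence is a commutator in $\SL_3(\O)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:nonreg} we may assume that $C$ is regular. It suffices to find a datum over $k$ that lies in $\Omega_\p$ for all $\p\notin S$. We choose its coordinates one after another.

Let $\Sigma_0\supsetneq S$ be a finite set containing the primes that divide $6$ and those modulo which $C$ is not regular. For $\p\in\Sigma_0\setminus S$, pick a datum in $\Omega_\p$ by Lemma \ref{L:local}(2). Its first coordinate $s_\p$ is integral, being $\tr B-1$.

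{\it Choice of $s$.} Choose $s\in\O$ so close to the $s_\p$ that it can replace them in these data. By one further congruence, make $g$ irreducible over $k$. Take $s$ so large at $w_0$ that $g$ splits over $k_{w_0}$. Let $E=k[T]/g$, and let $\lambda$ be the class of $T$, which is a unit outside $S$. Then $k[T]/f=k\times E$, and we write $\eta=(\alpha,\eta_1)$ and $\xi=\beta$.

Let $\Sigma_1$ consist of $\Sigma_0$ and the primes dividing $s^2-4$. By Lemma \ref{L:local}(3), at the new primes we also have data in $\Omega_\p$ with this $s$. Outside $\Sigma_1$, the polynomial $f$ is separable modulo $\p$.

{\it Choice of $v$.} Since $C$ is regular, its eigenvectors form a finite union of lines over $\bar k$. By strong approximation off this union, there is $v\in k^3$ with the following two properties. It is so close to the local vectors at $\Sigma_1\setminus S$ that it can replace them; in particular $r\ne0$. Outside $\Sigma_1$ it is integral, and $v$ and $Cv$ are independent modulo every prime.

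Let $\Sigma_2$ consist of $\Sigma_1$ and the primes dividing $r$. By Lemma \ref{L:local}(1), at the new primes we have data in $\Omega_\p$ with this $s$ and this $v$.

{\it Choice of $\eta_1$.} By Dirichlet's theorem, choose $\eta_1\in E^*$ so close to its local counterparts at $\Sigma_2\setminus S$ that it can replace them, and with divisor outside $\Sigma_2$ a single prime $\P$ of degree one. Let $\p$ be the prime of $k$ below $\P$, and put $\Sigma=\Sigma_2\cup\{\p\}$. At $\p$ take $\alpha_\p=1$, and a unit $\beta_\p$ such that $-N(\beta_\p)/r\equiv\lambda\pmod\P$. This is possible because $\p$ splits in $E$. By Lemma \ref{L:int}, the resulting datum lies in $\Omega_\p$.

{\it Choice of $\alpha$ and $\beta$.} For every prime of $\Sigma\setminus S$ we now have a local pair $(\alpha_\p,\beta_\p)$ that completes $s,v,\eta_1$ to a datum in $\Omega_\p$. Apply Proposition \ref{P:div} with
$$c=N(\eta_1)/r,\qquad c'=-1/r,$$
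so that $x=c\alpha$ and $y=c'N(\beta)$. We obtain a datum over $k$. It lies in $\Omega_\p$ for $\p\in\Sigma\setminus S$, because these sets are open.

Outside $\Sigma$ we have $\alpha\mid y-1$ and $\beta\mid x-\lambda$, and $\eta_1$, $r$, $g(1)$ are units. Since $f$ is separable there, this says that $\eta$ divides $T-y=(1-y,\lambda-y)$ and that $\xi$ divides $T-x$. So Lemma \ref{L:int} applies at every remaining prime. Thus $A,B\in\SL_3(\O)$ and $C=[A,B]$.
\end{proof}

\section{Unitriangular factorizations}\label{sec:four}
Let $U$ and $U^-$ be the groups of upper and lower unitriangular matrices over $\O$.

\begin{theorem}\label{T:four}
If $\O$ is admissible and $n\ge3$, then $\SL_n(\O)=U^-UU^-U$.
\end{theorem}

Three factors do not suffice, since the only diagonal matrix in $U^-UU^-$ or $UU^-U$ is the identity.

\begin{lemma}\label{L:line}
Let $M=(m_{ij})\in\SL_2(\O[t])$. Suppose that $m_{11}$ has degree exactly one, or is a unit of $\O$. Then for some $t\in\O$ there are $l\in U^-$ and $u\in U$ with $(lM(t)u)_{22}=1$.
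\end{lemma}

\begin{proof}
Write $\alpha=m_{11}(t)$, and suppose that $\alpha\ne0$. Since $\det M=1$, the condition $(lMu)_{22}=1$ is equivalent to
$$(\alpha l_{21}+m_{21})(\alpha u_{12}+m_{12})=\alpha-1 .$$
It suffices to find a nonzero $\beta\in\O$ with
\begin{equation}\label{E:four}
\beta\equiv m_{21}(t)\pmod\alpha,\qquad\beta\mid\alpha-1,
\end{equation}
for then $(\alpha-1)/\beta\equiv m_{12}(t)\pmod\alpha$. If $m_{11}$ is a unit, take $\beta=1$.

Otherwise let $\kappa\in k^*$ be the value of $m_{21}$ at the root of $m_{11}$. Choose $\Sigma\supset S$ so that $\kappa$ and the leading coefficient of $m_{11}$ are units outside $\Sigma$. Outside $\Sigma$, the parameter $t$ is integral when $\alpha$ is, and then $m_{21}(t)\equiv\kappa\pmod\alpha$.

For $\p\in\Sigma\setminus S$ choose an integral $t_\p$ with $\alpha_\p=m_{11}(t_\p)\ne0$. Put $\beta_\p=1$ if $\alpha_\p$ is a unit, and $\beta_\p=m_{21}(t_\p)$ if not. Then $\beta_\p$ is a unit, and \eqref{E:four} holds at $\p$ for all nearby pairs. Now apply Proposition \ref{P:div} with $E=k$, $c=\lambda=1$ and $c'=\kappa^{-1}$.
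\end{proof}

\begin{proof}[Proof of Theorem \ref{T:four}]
By \cite{BMS}, $\SL_n(\O)$ is generated by elementary matrices. By \cite[Lemma 7]{DV}, a unitriangular factorization of the elementary group in one degree gives a factorization of the same form in all larger degrees. So we may assume that $n=3$.

Let $G=(g_{ij})\in\SL_3(\O)$. For a column $v=(v_1,v_2,1)$ write $Gv=(z_1,z_2,z_3)$. The affine forms $z_1,z_2$ in $v_1,v_2$ have at most one common zero. The upper left $2\times2$ block of $G$ is nonzero modulo every prime. By strong approximation, $z_1$ and $z_2$ are therefore coprime for a Zariski dense set of $(v_1,v_2)\in\O^2$.

For such $v$ there is an integral row $w=(w_1,w_2,1)$ with $wGv=1$. The same equation holds for $w(t)=w+t(z_2,-z_1,0)$. Let $l$ and $u$ be obtained from the identity matrix by replacing the last row by $w(t)$ and the last column by $v$, respectively. Then $(lGu)_{33}=1$. The Schur complement of this entry is a matrix $M\in\SL_2(\O[t])$ with
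$$m_{11}=g_{11}-z_1\cdot(w(t)G)_1 .$$
The coefficient of $t$ here is $-z_1(z_2g_{11}-z_1g_{21})$.

If $(g_{11},g_{21})\ne(0,0)$, this coefficient is a nonzero polynomial in $v_1,v_2$, and we choose $v$ so that it does not vanish. If $g_{11}=g_{21}=0$ and $g_{12}\ne0$, we replace $G$ by its transpose, which preserves $U^-UU^-U$. If all three entries vanish, then $m_{11}=-g_{13}g_{31}$ is a unit.

In each case Lemma \ref{L:line} gives $t$, and $l_1,u_1$ in the upper left copy of $\SL_2$, such that the lower right principal minors of $l_1lGuu_1$ all equal $1$. This matrix therefore lies in $UU^-$, and $G\in U^-UU^-U$.
\end{proof}

\section{Totally imaginary examples}\label{sec:ex}
The non-complex place $w_0$ was used to arrange the reciprocity condition \eqref{E:J}. Without such a place there can be a genuine obstruction, which comes from the congruence kernel.

\begin{prop}\label{P:counter}
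Let $k$ contain a primitive cube root of unity $\omega$, and let $\O$ be its full ring of integers. Then some element of $\SL_3(\O)$ is not a commutator.
\end{prop}

\begin{proof}
Let $\Gamma(4)$ be the principal congruence subgroup of level $4\O$, and let $E(4)$ be the normal subgroup of $\SL_3(\O)$ generated by the elementary matrices in $\Gamma(4)$. Since $k$ is totally imaginary, the theorem of Bass, Milnor and Serre \cite[Theorem 4.1]{BMS} shows that $\Gamma(4)/E(4)$ has order two. It is therefore central in $\bar\Gamma=\SL_3(\O)/E(4)$.

Let $Z\in\Gamma(4)\setminus E(4)$, and suppose that $\omega Z=[A,B]$. Modulo $4$, the matrix $A$ is conjugate to $\omega A$, and $\omega-1$ is a unit. So $\tr A\equiv\tr A^{-1}\equiv0$, and $A^3\in\Gamma(4)$ by the Cayley--Hamilton theorem. Thus both $A^3$ and $[A,B]$ are central in $\bar\Gamma$. In $\bar\Gamma$ we get $Z=[A,B]^3=[A^3,B]=1$, a contradiction.
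\end{proof}

\begin{example}
Let $\zeta$ be a primitive twelfth root of unity. The ring $\Z[\zeta]$ is principal and has infinitely many units, but $\SL_3(\Z[\zeta])$ contains a non-commutator. By Theorem \ref{T:main}, every element of this group becomes a commutator as soon as any one nonzero non-unit is inverted.
\end{example}

\end{document}
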